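\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Tree}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Banach}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\setsep}{:\;}

\begin{document}

\title[Complexity of spheres]{Complexity of spheres: Uniform and coarse classification of separable Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniform homeomorphism between unit spheres of separable Banach spaces is a complete analytic equivalence relation. We also prove that uniform embeddability and coarse embeddability between separable Banach spaces are complete analytic quasi-orders. Both results come from one construction. It realizes an arbitrary analytic quasi-order by complemented subspaces of a fixed space of cotype $2$. Related points are sent to spaces comparable by a complemented linear embedding. For unrelated points, the first space does not embed coarsely into the second, and even its unit sphere does not embed there uniformly.
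\end{abstract}
\maketitle

\section*{Introduction}

Invariant descriptive set theory compares classification problems by means of Borel reductions. An analytic equivalence relation is \emph{complete} if every analytic equivalence relation is Borel reducible to it, and complete analytic quasi-orders are defined in the same way. Among separable Banach spaces, linear isometry is as complex as the universal orbit equivalence relation \cite{Mel}, while isomorphism and Lipschitz isomorphism are complete \cite{FLR}.

C\'uth, Doucha and Kurka \cite{CDK1,CDK2} extended this theory to the distances of metric geometry and functional analysis. They conjectured that the relation $E^\rho$ of being at finite distance is complete whenever $\rho$ has the complexity of the Gromov-Hausdorff distance. For the net distance and the uniform distance between Banach spaces, $E^\rho$ is coarse equivalence and uniform homeomorphism, respectively. The complexity of the latter is the subject of \cite[Problem 23]{FLR}, and Gao, Jackson and Sar\i{} \cite{GJS} reduced the complete $K_\sigma$ equivalence relation to it.
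\medskip

These lower bounds use the fact that the maps in question remember some linear structure. Lipschitz maps can be differentiated, and uniform homeomorphisms preserve the finite-dimensional subspaces, by Ribe's theorem \cite{Rib}. This paper is about the much weaker notions for which both tools fail: uniform homeomorphisms of \emph{unit spheres}, and uniform and coarse \emph{embeddings} with arbitrary moduli.

Unit spheres are known mainly for their flexibility (see \cite[Chapter 9]{BL}). The Mazur maps identify the spheres of all the spaces $\ell_p$, $1\le p<\infty$. By a theorem of Odell and Schlumprecht \cite{OS}, every space with an unconditional basis and finite cotype has the same sphere as $\ell_2$, up to uniform homeomorphism. Obstructions to uniform or coarse embeddings were found by Enflo \cite{Enf}, Raynaud \cite{Ray}, Kalton \cite{Kal}, and Mendel and Naor \cite{MN}, among others, and ordinal ranks for such embeddings are studied in \cite{BR}. We know of no earlier result that locates the classification of spheres, or either of the two quasi-orders, in the hierarchy of Borel reducibility. We show that all three are at the top.

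\begin{thmx}\label{thm:A}
Uniform homeomorphism between unit spheres of separable Banach spaces is a complete analytic equivalence relation. The same holds for unit balls.
\end{thmx}

\begin{thmx}\label{thm:B}
Uniform embeddability and coarse embeddability between separable Banach spaces, and uniform embeddability between their unit spheres, are complete analytic quasi-orders.
\end{thmx}

Both follow from the next theorem. We write $S_X$ for the unit sphere of $X$. For a map $f$ between subsets of Banach spaces, we put
\begin{align*}
\omega_f(r)&=\sup\{\|f(x)-f(y)\|\setsep \|x-y\|\le r\},\\
\kappa_f(r)&=\inf\{\|f(x)-f(y)\|\setsep \|x-y\|\ge r\}.
\end{align*}

\begin{thmx}\label{thm:C}
There are a separable Banach space $\XX$ of cotype $2$ and a constant $C$ with the following property. For every analytic quasi-order $R$ on $2^\Nat$ there is a continuous assignment $\alpha\mapsto X_\alpha$ of complemented subspaces of $\XX$ such that:
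\begin{enumerate}
\item If $\alpha R\beta$, then $X_\alpha$ is isomorphic to a complemented subspace of $X_\beta$. If also $\beta R\alpha$, then $X_\alpha$ and $X_\beta$ are isomorphic.
\item If $\alpha R\beta$ fails, then every map $f:S_{X_\alpha}\to X_\beta$ satisfies
\[
\kappa_f(1/4)\le C\,\omega_f(r)\qquad\text{for all } r>0.
\]
In particular, $S_{X_\alpha}$ does not embed uniformly into $X_\beta$, and $X_\alpha$ does not embed coarsely into $X_\beta$.
\end{enumerate}
\end{thmx}

Theorem~\ref{thm:C} applies equally to every finer notion of equivalence that is implied by isomorphism. Thus it also gives the completeness of uniform homeomorphism and of coarse equivalence of the whole spaces. It confirms the conjecture from \cite{CDK1} for the Gromov-Hausdorff, Hausdorff-Lipschitz and net distances (Corollary~\ref{cor:distances}).
\medskip

As in \cite{FLR}, we start from the representation of analytic quasi-orders by trees due to Louveau and Rosendal \cite{LR}. We then have to attach to a tree a Banach space in which an arbitrary uniformly continuous map can detect an infinite branch with prescribed labels. The proof has three ingredients.
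\begin{itemize}[leftmargin=*]
\item Every metric space carries a natural kernel that is positive definite up to a small error in the $\ell_1$-norm, and such a kernel defines a norm. This lets us work with metric spaces designed for the purpose. The proof uses Maurey's sampling method \cite{Pis} and the fact that a few points look like an ultrametric space at most scales. For other contrasts between small subsets and the whole of a metric space, see \cite{CMM}.
\item The labels are represented by random graphs of large girth \cite{Erd}. A counting argument in the spirit of Matou\v sek \cite{Mat} shows that each of these graphs behaves like an expander with respect to the part of the space built from all the other graphs. So an embedding has to use nodes with the correct labels.
\item Kalton's interlacing graphs \cite{Kal} prevent these nodes from escaping to infinity within a level of the tree. This produces the branch.
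\end{itemize}

Section~\ref{section:prelim} fixes the notation. In Section~\ref{section:spaces} we construct the spaces from given graphs, and in Section~\ref{section:graphs} we choose the graphs. Section~\ref{section:branches} contains the non-embedding argument, and Section~\ref{section:main} the proofs of the main theorems. We close with some questions in Section~\ref{section:problems}.

\section{Preliminaries}\label{section:prelim}

Banach spaces are real, $\Nat=\{0,1,\dots\}$ and $[n]=\{1,\dots,n\}$. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. The symbol $\EE$ denotes an expectation, taken over a finite set with respect to the uniform measure. For cotype, Grothendieck's inequality and Pe\l czy\'nski's decomposition method we refer to \cite{AK}.

\subsection{Coding and embeddings}
We use the Polish space $\Banach$ of infinite-dimensional separable Banach spaces from \cite{CDK1}. Its elements are the norms on $c_{00}$, with the topology of pointwise convergence on rational vectors, and a norm codes its completion. Continuity in Theorem~\ref{thm:C} refers to this space.

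A map $f$ is a \emph{uniform embedding} if $\lim_{r\to0}\omega_f(r)=0$ and $\kappa_f(r)>0$ for all $r>0$. It is a \emph{coarse embedding} if $\omega_f(r)<\infty$ for all $r$ and $\lim_{r\to\infty}\kappa_f(r)=\infty$. All the relations in Theorems~\ref{thm:A} and~\ref{thm:B} are analytic. Indeed, each is witnessed by a map defined on a dense sequence, and the conditions on such a map are Borel.

\subsection{Trees}
For finite sequences, $s\preceq t$ means that $s$ is an initial segment of $t$. We write $|t|$ for the length of $t$, and $t|n$ for its initial segment of length $n$. Let $\Tree=(2\times\Nat)^{<\Nat}$. We view a \emph{node} $t\in\Tree$ as a pair $(u,a)\in 2^{<\Nat}\times\Nat^{<\Nat}$ with $|u|=|a|$, and we call $\lambda(t)=u$ its \emph{label}. A \emph{tree} is a non-empty subset of $\Tree$ closed under initial segments. For a tree $T$, let $\partial T$ be the set of minimal nodes of $\Tree\setminus T$, and let
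\[
A(T)=\{\alpha\in2^\Nat\setsep \exists b\in\Nat^\Nat\ \forall n\ \ (\alpha|n,b|n)\in T\}.
\]

We use the following part of the normal form theorem from \cite{LR}, which is also stated in \cite{FLR}. Sums of sequences are taken coordinatewise.

\begin{thm}[Louveau, Rosendal]\label{thm:LR}
For every analytic quasi-order $R$ on $2^\Nat$ there is a set $Z\subseteq(2\times2\times\Nat)^{<\Nat}$, closed under initial segments, such that
\begin{enumerate}
\item $\alpha R\beta$ if and only if there is $b\in\Nat^\Nat$ with $(\alpha|n,\beta|n,b|n)\in Z$ for all $n$;
\item if $(u,u',a)\in Z$ and $(u',u'',a')\in Z$, then $(u,u'',a+a')\in Z$.
\end{enumerate}
\end{thm}

\section{From trees to Banach spaces}\label{section:spaces}

In this section we are given, for every non-empty $u\in2^{<\Nat}$, a finite graph $G_u$ with vertex set $V_u\neq\emptyset$ and path metric $d_u$, which may take the value $\infty$. The sets $V_u$ are regarded as pairwise disjoint. We are also given integers $4\le p_1<p_2<\cdots$, and we put
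\[
\eps_k=1/p_k,\qquad J_k=p_k^{12},\qquad m_k=2^{J_k}+1 .
\]
These data will be specified in Section~\ref{section:graphs}.

\subsection{Histories and flags}
A \emph{history} is a pair $h=(t,v)$, where $t\in\Tree$ has some length $n$ and label $u$, and $v=(v_1,\dots,v_n)$ with $v_l\in V_{u|l}$. We say that $h$ \emph{lies over} $t$ and that it \emph{visits} the graph $G_{u|l}$ at the vertex $v_l$. Histories are finite sequences and are ordered by $\preceq$. For $h$ as above and $h'=(t',v')$, put
\[
\delta(h,h')=\sum_{l=1}^{n}d_{u|l}(v_l,v'_l)\quad\text{if }t\preceq t',\qquad \delta(h,h')=\infty\quad\text{otherwise.}
\]
The function $\delta$ is not symmetric. It satisfies $\delta(h,h'')\le\delta(h,h')+\delta(h',h'')$, and $\delta(h,h')=0$ if and only if $h\preceq h'$.

\begin{defin}
An \emph{$m$-flag} is a sequence of histories $x=(x^1,x^2,\dots)$ such that $x^1\succeq x^2\succeq\cdots$ and $x^r$ is empty for $r>m$. For $m$-flags $x$ and $y$, let $d(x,y)$ be the least $D\in\Nat$ such that
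\[
\delta(x^{r+D},y^r)\le D\quad\text{and}\quad\delta(y^{r+D},x^r)\le D\qquad\text{for all }r\ge1 .
\]
\end{defin}

This is modelled on the interleaving distance of \cite{CCGGO}. The value $D=m$ always works, so $d\le m$. The two properties of $\delta$ show that $d$ is a metric.

For a non-empty node $s$, let $\ell_s(x)$ be the number of $r$ such that $x^r$ lies over an extension of $s$. For a tree $U$, let $\ell_U(x)$ be the number of $r$ such that $x^r$ lies over a node outside $U$. At most one $s\in\partial U$ has $\ell_s(x)>0$, so $\ell_U(x)=\sum_{s\in\partial U}\ell_s(x)$, and the sum can be replaced by a maximum. Let $\pi_Ux$ be the flag obtained by replacing each $x^r$ with its longest initial segment that lies over a node of $U$.

\begin{lemma}\label{lem:flags}
The functions $\ell_s$ and $\ell_U$ are $1$-Lipschitz, and $d(x,\pi_Ux)\le\ell_U(x)$.
\end{lemma}
\begin{proof}
Let $D=d(x,y)$, and suppose that $r=\ell_s(x)-D\ge1$. Then $x^{r+D}$ lies over an extension of $s$. So does $y^r$, since $\delta(x^{r+D},y^r)<\infty$. Hence $\ell_s(y)\ge r$. This proves the assertion for $\ell_s$, and therefore for $\ell_U$.

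Now let $D=\ell_U(x)$ and $y=\pi_Ux$. For $r\ge1$, the history $x^{r+D}$ lies over a node of $U$, so $x^{r+D}\preceq y^r$. Clearly also $y^{r+D}\preceq x^r$.
\end{proof}

\subsection{An almost positive form}
Let $\Gamma^k$ be the set of all quadruples $\gamma=(k,c,x,I)$, where $c\in\Nat$, $x$ is an $m_k$-flag and $I\subseteq[J_k]$. The index $c$ only provides infinitely many copies, and $I$ is a set of scales. Let $\Gamma=\bigcup_{k\ge1}\Gamma^k$. For $\gamma$ as above and $\gamma'=(k',c',x',I')$, put
\[
K(\gamma,\gamma')=\frac1{J_k}\,\#\{j\in I\cap I'\setsep d(x,x')\le2^j\}
\]
if $(k,c)=(k',c')$, and $K(\gamma,\gamma')=0$ otherwise.

Let $(e_\gamma)$ be the unit vectors of $c_{00}(\Gamma)$. Let $q$ be the symmetric bilinear form with $q(e_\gamma,e_{\gamma'})=K(\gamma,\gamma')$, and write $q(z)=q(z,z)$. Denote by $z_k$ the restriction of $z$ to $\Gamma^k$, and put
\[
\|z\|_0=\sum_k\eps_k\|z_k\|_{\ell_1}.
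\]

\begin{lemma}\label{lem:positive}
If $z_k=0$ for all $k<i$, then $q(z)\ge-3\eps_i^2\|z\|_0^2$. In particular, $q(z)\ge-\frac14\|z\|_0^2$ for all $z\in c_{00}(\Gamma)$.
\end{lemma}
\begin{proof}
Since $q(z)=\sum_kq(z_k)$, it suffices to show that $q(z)\ge-3\eps_k^4$ whenever $z=z_k$ and $\|z\|_{\ell_1}=1$. Put $n=p_k^4$, so that $J_k=n^3$. Choose $\gamma_1,\dots,\gamma_n$ independently, taking each $\gamma$ with probability $|z(\gamma)|$. Write $\gamma_a=(k,c_a,x_a,I_a)$, let $\theta_a$ be the sign of $z(\gamma_a)$, and consider
\[
\Sigma=\sum_{a,b\le n}\theta_a\theta_bK(\gamma_a,\gamma_b).
\]
Each term with $a\ne b$ has expectation $q(z)$. Hence $\EE\Sigma\le n+n(n-1)q(z)$.

On the other hand, $\Sigma$ is the average over $j\in[J_k]$ of the numbers $\Sigma_j=\sum\theta_a\theta_b$, where the sum runs over the pairs with $j\in I_a\cap I_b$, $c_a=c_b$ and $d(x_a,x_b)\le2^j$. For all but at most $\binom n2$ values of $j$, none of the distances $d(x_a,x_b)$ lies in $(2^j,2^{j+1}]$. For such a $j$, the pairs in question form an equivalence relation on $\{a\setsep j\in I_a\}$, so $\Sigma_j$ is a sum of squares. For the remaining $j$ we have $\Sigma_j\ge-n(n-1)$. Therefore $\Sigma\ge-n(n-1)\binom n2/J_k$, and
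\[
q(z)\ge-\frac1{n-1}-\frac1{2n}\ge-\frac3n=-3\eps_k^4 .\qedhere
\]
\end{proof}

We may thus define
\[
\nu(z)=\big(q(z)+\|z\|_0^2\big)^{1/2},
\]
and we have $\|z\|_0^2\le2\nu(z)^2$. The function $\nu$ need not be convex, but it is equivalent to a norm.

\begin{lemma}\label{lem:norm}
There is a norm $\|\cdot\|$ on $c_{00}(\Gamma)$ such that $\nu(z)\le\|z\|\le4\nu(z)$ for all $z$. This norm has cotype $2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:positive}, $q(z\pm y)\ge-\frac12(\|z\|_0^2+\|y\|_0^2)$. Hence $2|q(z,y)|\le\nu(z)^2+\nu(y)^2$, and by homogeneity $|q(z,y)|\le\nu(z)\nu(y)$. So
\[
\sigma(z)=\sup\{|q(z,y)|\setsep\nu(y)\le1\}
\]
is a seminorm with $\sigma\le\nu$. Put $\|z\|=\sigma(z)+2\|z\|_0$. Then $\|z\|\le(1+2\sqrt2)\nu(z)$, and
\[
\nu(z)^2=q(z)+\|z\|_0^2\le\sigma(z)\nu(z)+2\|z\|_0\,\nu(z)=\|z\|\,\nu(z).
\]

The space $\ell_1$ has cotype $2$ with constant $\sqrt2$. So for independent random signs $\theta_a$ and vectors $y_a$,
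\[
\EE\,\nu\Big(\sum_a\theta_ay_a\Big)^2\ge\sum_a\Big(q(y_a)+\tfrac12\|y_a\|_0^2\Big)\ge\frac13\sum_a\nu(y_a)^2,
\]
where the last step uses Lemma~\ref{lem:positive}.
\end{proof}

\begin{defin}
Let $\XX$ be the completion of $(c_{00}(\Gamma),\|\cdot\|)$. For a tree $T$, let $\Gamma_T$ be the set of all $(k,c,x,I)\in\Gamma$ such that $x^1$ lies over a node of $T$. Let $X_T$ be the closed linear span of $\{e_\gamma\setsep\gamma\in\Gamma_T\}$ in $\XX$.
\end{defin}

\subsection{Cutting along a subtree}
For a tree $U$ and a non-empty node $s$, we define linear operators $P_U$ and $Q_s$ on $c_{00}(\Gamma)$. If $\gamma=(k,c,x,I)$, then
\begin{align*}
P_Ue_\gamma&=e_{(k,\,c,\,\pi_Ux,\,\{j\in I\,:\,2^j\ge\ell_U(x)\})},\\
Q_se_\gamma&=e_{(k,\,c,\,x,\,\{j\in I\,:\,2^j<\ell_s(x)\})}\quad\text{if }\ell_s(x)>0,
\end{align*}
and $Q_se_\gamma=0$ if $\ell_s(x)=0$.

\begin{lemma}\label{lem:cut}
For every tree $U$ and every $z\in c_{00}(\Gamma)$,
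\begin{gather}
\nu(P_Uz)^2+\sum_{s\in\partial U}\nu(Q_sz)^2\le4\nu(z)^2,\label{eq:upper}\\
\nu(z)^2\le\nu(P_Uz)^2+\sum_{s\in\partial U}\nu(Q_sz)^2+2\|z\|_0^2.\label{eq:lower}
\end{gather}
\end{lemma}
\begin{proof}
Let $\gamma=(k,c,x,I)$ and $\gamma'=(k,c,x',I')$. We claim that
\begin{equation}\label{eq:kernel}
\Big|q(e_\gamma,e_{\gamma'})-q(P_Ue_\gamma,P_Ue_{\gamma'})-\sum_{s\in\partial U}q(Q_se_\gamma,Q_se_{\gamma'})\Big|\le\frac3{J_k}.
\end{equation}
We may assume that $\ell_U(x)\le\ell_U(x')$. We split the scales $j\in I\cap I'$ into three groups and use Lemma~\ref{lem:flags}.

\emph{Scales with $2^j<\ell_U(x)$.} Let $s\in\partial U$ satisfy $\ell_s(x)=\ell_U(x)$. If $d(x,x')\le2^j$, then $\ell_s(x')>0$, and so $\ell_s(x')=\ell_U(x')$. Hence such a scale contributes equally to the first term and to the sum over $s$. It does not contribute to the second term.

\emph{Scales with $\ell_U(x)\le2^j<\ell_U(x')$.} These can contribute only to the first term, and only if $d(x,x')\le2^j$. In that case $\ell_U(x')\in(2^j,2^{j+1}]$, which happens for at most one $j$.

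\emph{Scales with $\ell_U(x')\le2^j$.} These do not contribute to the sum over $s$. The distances $d(x,x')$ and $d(\pi_Ux,\pi_Ux')$ differ by at most $2^{j+1}$. So the contributions to the first two terms differ only if the larger of the two distances lies in $(2^j,3\cdot2^j]$. This happens for at most two values of $j$.

This proves \eqref{eq:kernel}. If $\gamma$ and $\gamma'$ differ in $k$ or $c$, then all its terms vanish. Consequently,
\[
\Big|q(z)-q(P_Uz)-\sum_{s\in\partial U}q(Q_sz)\Big|\le\sum_k\frac{3\|z_k\|_{\ell_1}^2}{J_k}\le\frac12\|z\|_0^2 .
\]
Moreover, $\|P_Uz\|_0\le\|z\|_0$ and $\sum_{s\in\partial U}\|Q_sz\|_0\le\|z\|_0$. Thus the left-hand side of \eqref{eq:upper} is at most $\nu(z)^2+\frac32\|z\|_0^2\le4\nu(z)^2$. Inequality \eqref{eq:lower} follows from the same estimate of $q(z)$.
\end{proof}

So $P_U$ and $Q_s$ extend to bounded operators on $\XX$. The operator $P_U$ is a projection onto $X_U$, and $Q_s$ vanishes on $X_T$ if $s\notin T$. Also $Q_{s'}Q_s=Q_{s'}$ for $s\preceq s'$. Applying \eqref{eq:upper} to the tree of all nodes of length less than $N$, we obtain for $z\in\XX$ and $1\le|s|\le N$ that
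\begin{equation}\label{eq:levels}
\sum_{|s'|=N}\|Q_{s'}z\|^2\lesssim\|z\|^2
\qquad\text{and}\qquad
\sum_{|s'|=N,\ s'\succeq s}\|Q_{s'}z\|^2\lesssim\|Q_sz\|^2 .
\end{equation}

\begin{prop}\label{prop:linear}
Let $T$ and $T'$ be trees. If there is a label-preserving order isomorphism of $T$ onto a tree $U\subseteq T'$, then $X_T$ is isomorphic to a complemented subspace of $X_{T'}$. If this holds in both directions, then $X_T$ and $X_{T'}$ are isomorphic.
\end{prop}
\begin{proof}
The isomorphism acts on histories by changing the node and keeping the vertices, and this action preserves $\delta$. So it induces a bijection $\Gamma_T\to\Gamma_U$ that preserves $k$ and $K$. The resulting linear map preserves $\nu$. Hence $X_T$ is isomorphic to $X_U$, which is complemented in $X_{T'}$ by $P_U$.

Split a vector as $z=z'+z''$ according to the parity of the index $c$. Then $q(z)=q(z')+q(z'')$ and $\|z\|_0=\|z'\|_0+\|z''\|_0$. It follows that every space $X_T$ is isomorphic to its square. The second assertion now follows by Pe\l czy\'nski's decomposition method.
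\end{proof}

\section{Choice of the graphs}\label{section:graphs}

We choose the graphs one at a time. With respect to a given graph, the earlier ones are small and the later ones look like forests. We first show that such graphs can produce only few distance patterns. The colourings in the proof are the colour-coding trick of \cite{AYZ}.

\subsection{Counting the patterns}

\begin{lemma}\label{lem:count}
Fix $m\ge1$, a finite set $O$ of labels, and the graphs $G_u$ for $u\in O$. Let $\mathcal D_n$ be the set of all matrices
\[
\big(\min\{\delta(h_a,h_b),m+1\}\big)_{a,b\le n}
\]
that arise from some choice of the remaining graphs and some histories $h_1,\dots,h_n$ such that every visited graph $G_u$ with $u\notin O$ has girth greater than $n^2m$. Then $\log\#\mathcal D_n=O(n\log^2n)$.
\end{lemma}
\begin{proof}
Call a relation on $[n]$ a \emph{tree relation} if it has the form $\{(a,b)\setsep\tau_a\preceq\tau_b\}$ for some finite sequences $\tau_1,\dots,\tau_n$. To determine it, it suffices to give for each $a$ the least $b$ with $\tau_b=\tau_a$, and an index of the longest proper initial segment of $\tau_a$ on the list, if there is one. So there are at most $(n+1)^{2n}$ tree relations.

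Let $h_a=(t_a,v^a)$. The condition $t_a\preceq t_b$ defines a tree relation. For the pairs that satisfy it, write $\delta(h_a,h_b)=\delta'_{ab}+\delta''_{ab}$, where $\delta'_{ab}$ collects the summands with labels in $O$. The numbers $\delta'_{ab}$ are determined once we record, for each $a$ and each $u\in O$, whether $h_a$ visits $G_u$ and at which vertex. There are $e^{O(n)}$ such records.

Let $u\notin O$ be such that $G_u$ is visited. At most $n$ of its vertices are visited. Join every two of them that are at distance at most $m$ by a geodesic. The visited vertices and these geodesics form a subgraph with at most $n^2m$ edges, which is therefore a forest. Attach each of its components to a new root by a path of length $m+1$. For a visited vertex $v$, let $F(v)$ be the set of edges on the path from the root to $v$. Then
\[
\min\{\#(F(v)\triangle F(w)),m+1\}=\min\{d_u(v,w),m+1\}.
\]
Use disjoint edge sets for different labels, and put $F(v)=\emptyset$ for vertices with labels in $O$. For $t_a\preceq t_b$, the set
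\[
\Delta_{ab}=\bigcup_{l\le|t_a|}F(v^a_l)\triangle F(v^b_l)
\]
then satisfies $\min\{\#\Delta_{ab},m+1\}=\min\{\delta''_{ab},m+1\}$.

Colour all these edges independently at random with $(m+1)^2$ colours. A given set of at most $m+1$ edges receives distinct colours with probability at least $1/2$. By a union bound over the pairs $(a,b)$, there are $\lceil2\log_2n\rceil+1$ colourings $\chi$ such that, for every pair,
\[
\min\{\#\Delta_{ab},m+1\}=\max_\chi\min\{\#\chi(\Delta_{ab}),m+1\}.
\]
For one such $\chi$ and one colour $c$, let $\tau_a$ be the sequence of length $|t_a|$ whose $l$-th term consists of the $l$-th term of $t_a$ and the set $F(v_l^a)\cap\chi^{-1}(c)$. If $t_a\preceq t_b$, then $c\notin\chi(\Delta_{ab})$ if and only if $\tau_a\preceq\tau_b$. So the matrix is determined by one record and $O(\log n)$ tree relations.
\end{proof}

\subsection{Random graphs}
We give each edge of a graph one orientation, so that the edge set $E$ is a subset of $V\times V$. For $\Phi:V\times V\to\Rea$, put
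\[
\Lambda(\Phi)=\EE_{(v,w)\in E}\,\Phi(v,w)-\EE_{(v,w)\in V\times V}\,\Phi(v,w).
\]

\begin{lemma}\label{lem:random}
Let $g\ge2$ be an integer and let $\eta>0$. For every $n$, let $\mathcal F_n$ be a set of functions $[n]^2\to[-1,1]$, and suppose that $\log\#\mathcal F_n=O(n\log^2n)$. Then for all large $n$ there is a graph on $[n]$ such that
\begin{enumerate}
\item its girth is greater than $g$;
\item at least half of all pairs of vertices are at distance greater than $g$;
\item $|\Lambda(\Phi)|\le\eta$ for all $\Phi\in\mathcal F_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $M=\lceil n^{1+1/(2g)}\rceil$ independent uniformly distributed elements of $[n]^2$, and regard them as the edges of a multigraph. By Hoeffding's inequality, a fixed $\Phi$ has $|\Lambda(\Phi)|>\eta/2$ with probability at most $2\exp(-\eta^2M/8)$. So with probability tending to $1$, this happens for no $\Phi\in\mathcal F_n$.

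For $l\le g$, the expected number of cycles of length $l$, including loops and double edges, is at most $(2M/n)^l=O(\sqrt n)$. The expected number of paths of length $l$ is at most $n(2M/n)^l=O(n^{3/2})$. Hence, with probability tending to $1$, condition (2) holds and there are at most $n$ cycles of length at most $g$. Delete one edge from each such cycle. Since $n=o(M)$, this changes each $\Lambda(\Phi)$ by $o(1)$, uniformly in $\Phi$.
\end{proof}

We now fix the data from Section~\ref{section:spaces}. Enumerate the non-empty elements of $2^{<\Nat}$ as $u_1,u_2,\dots$. The graph $G_{u_i}$ will have $n_i$ vertices. Put $n_0=1$ and $p_1=4$. Suppose that $p_1,\dots,p_i$ and $G_{u_1},\dots,G_{u_{i-1}}$ have been chosen. Let $\mathcal F_n$ consist of the functions
\begin{equation}\label{eq:family}
(v,w)\mapsto\theta_v\theta'_w
\qquad\text{and}\qquad
(v,w)\mapsto\theta_v\theta'_wK(\gamma_v,\gamma'_w).
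\end{equation}
Here $\theta,\theta'\in\{-1,1\}^n$ and $\gamma_v,\gamma'_w\in\Gamma^1\cup\dots\cup\Gamma^i$. We allow every choice of the graphs not yet defined, but we require that, apart from $G_{u_1},\dots,G_{u_{i-1}}$, the flags involved visit only graphs of girth greater than $(2m_in)^3$.

A function of the second kind is determined by three pieces of information:
\begin{itemize}[leftmargin=*]
\item the signs, the indices $k$ and the sets $I$, for which there are $e^{O(n)}$ possibilities;
\item the pattern of equalities between the indices $c$, for which there are at most $(2n)^{2n}$ possibilities;
\item the values of $\min\{\delta,m_i+1\}$ on the $2m_in$ histories $x^r$, $r\le m_i$, of the flags involved.
\end{itemize}
By Lemma~\ref{lem:count}, we have $\log\#\mathcal F_n=O(n\log^2n)$. Let $G_{u_i}$ be a graph on $n_i>n_{i-1}$ vertices given by Lemma~\ref{lem:random} for
\[
g=(2m_in_{i-1})^3\qquad\text{and}\qquad\eta=\eps_i^3 .
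\]
Then choose $p_{i+1}>p_i$ so large that
\begin{equation}\label{eq:next}
6\eps_{i+1}^2n_i\le\eps_i .
\end{equation}
This completes the construction. Every graph $G_{u_l}$ with $l>i$ has girth greater than $(2m_in_i)^3$. So the condition on the flags in \eqref{eq:family} holds, for $n=n_i$, whenever they do not visit $G_{u_i}$.

\subsection{A Poincar\'e inequality}
The next proposition says that a map on $G_u$ which keeps the edges short can separate typical pairs of vertices only by using the nodes with label $u$.

\begin{prop}\label{prop:poincare}
Let $u=u_i$, and let $g:V_u\to\XX$. Suppose that $\|g(v)\|\le B$ for all vertices $v$, and that $\|g(v)-g(w)\|\le L$ for all edges $(v,w)$. Then
\[
\EE_{v,w\in V_u}\|g(v)-g(w)\|^2\lesssim L^2+\eps_iB^2+\sum_{\lambda(s)=u}\EE_{v\in V_u}\|Q_sg(v)\|^2 .
\]
\end{prop}
\begin{proof}
Let $\Lambda$ refer to the graph $G_u$. We have $|\Lambda(\theta_v\theta'_w)|\le\eps_i^3$ for all choices of signs. So by Grothendieck's inequality, any vectors $\xi_v,\zeta_w$ in a Hilbert space satisfy
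\begin{equation}\label{eq:groth}
\big|\Lambda\big(\langle\xi_v,\zeta_w\rangle\big)\big|\lesssim\eps_i^3\,\max_v\|\xi_v\|\,\max_w\|\zeta_w\| .
\end{equation}
Consider the tree $U=\{t\in\Tree\setsep u\not\preceq\lambda(t)\}$. We have $\partial U=\{s\setsep\lambda(s)=u\}$, and histories over $U$ do not visit $G_u$. In the first two steps, $(y_v)_{v\in V_u}$ are vectors in $c_{00}(\Gamma)$ with $\nu(y_v)\le1$. Then $\|y_v\|_0^2\le2$ and $|q(y_v)|\le1$.

\medskip
\noindent\emph{First step: $|\Lambda(\|y_v-y_w\|_0^2)|\lesssim\eps_i$.}\\
Give $\Gamma\times\Rea$ the measure that equals $\eps_k$ times the Lebesgue measure on $\{\gamma\}\times\Rea$ for $\gamma\in\Gamma^k$. Let $\xi_v\in L_2(\Gamma\times\Rea)$ be the indicator of the set of all $(\gamma,a)$ with $a$ between $0$ and $y_v(\gamma)$. Then $\|\xi_v\|^2=\|y_v\|_0$ and
\[
\|y_v-y_w\|_0^2=\big(\|\xi_v\|^2+\|\xi_w\|^2-2\langle\xi_v,\xi_w\rangle\big)^2 .
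\]
Expand the square, and note that $\langle\xi_v,\xi_w\rangle^2=\langle\xi_v\otimes\xi_v,\xi_w\otimes\xi_w\rangle$. Each term is the inner product of a bounded vector depending on $v$ with a bounded vector depending on $w$. So \eqref{eq:groth} applies.

\medskip
\noindent\emph{Second step: if all $y_v$ are supported in $\Gamma_U$, then $|\Lambda(q(y_v-y_w))|\lesssim\eps_i$.}\\
Write $y_v=y'_v+y''_v$, where $y'_v$ is the part supported in $\Gamma^1\cup\dots\cup\Gamma^i$. Then
\[
q(y_v-y_w)=q(y_v)+q(y_w)-2q(y'_v,y'_w)-2q(y''_v,y''_w).
\]
The first two terms are covered by \eqref{eq:groth}.

For the third term, note that $\|y'_v\|_{\ell_1}\le2/\eps_i$. So $\eps_iy'_v/2$ is a convex combination of vectors $\pm e_\gamma$ with $\gamma\in\Gamma_U\cap(\Gamma^1\cup\dots\cup\Gamma^i)$. By bilinearity, the function $(v,w)\mapsto\eps_i^2q(y'_v,y'_w)/4$ is a convex combination of functions of the second kind in \eqref{eq:family}, all of which belong to $\mathcal F_{n_i}$. Hence $|\Lambda(q(y'_v,y'_w))|\le4\eps_i$.

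For the last term, Lemma~\ref{lem:positive} and \eqref{eq:next} give, for all real numbers $a_v$,
\[
q\Big(\sum_va_vy''_v\Big)\ge-3\eps_{i+1}^2\cdot2\Big(\sum_v|a_v|\Big)^2\ge-\eps_i\sum_va_v^2 .
\]
So the matrix $(q(y''_v,y''_w))_{v,w}+\eps_i\,\mathrm{Id}$ is the Gram matrix of some vectors in a Hilbert space. Its diagonal entries are at most $2$, because $q(y''_v)=q(y_v)-q(y'_v)\le3/2$. Now \eqref{eq:groth} gives $|\Lambda(q(y''_v,y''_w))|\lesssim\eps_i$.

\medskip
\noindent\emph{Third step: conclusion.}\\
By \eqref{eq:levels} and density, we may assume that $g$ takes values in $c_{00}(\Gamma)$. We may also assume that $B>0$. Put $z_{vw}=g(v)-g(w)$. By \eqref{eq:upper}, we have $\nu(P_Ug(v))\le2B$ for all $v$, and $\nu(P_Uz_{vw})\le2L$ on edges. Apply the first step to $g/B$, and both steps to $P_Ug/(2B)$. We obtain
\[
\EE_{v,w}\|z_{vw}\|_0^2\lesssim L^2+\eps_iB^2
\qquad\text{and}\qquad
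\EE_{v,w}\,\nu(P_Uz_{vw})^2\lesssim L^2+\eps_iB^2 .
\]
Also $\EE_{v,w}\|Q_sz_{vw}\|^2\le4\,\EE_v\|Q_sg(v)\|^2$. It remains to average \eqref{eq:lower} over all pairs $(v,w)$.
\end{proof}

\section{Uniformly continuous maps detect branches}\label{section:branches}

Let $[\Nat]^m$ be the set of all tuples $\bar n=(n_1,\dots,n_m)$ of natural numbers with $n_1<\dots<n_m$; in this section these letters are variables. Two tuples \emph{interlace} if $n_1<n'_1<n_2<\dots<n_m<n'_m$. Fix a non-principal ultrafilter on $\Nat$, and write $\lim_{\bar n}$ for the iterated limit $\lim_{n_1}\cdots\lim_{n_m}$ along it. The next lemma is the Hilbert space case of an argument of Kalton \cite{Kal}.

\begin{lemma}\label{lem:kalton}
Let $h$ be a bounded map from $[\Nat]^m$ to a Hilbert space such that $\|h(\bar n)-h(\bar n')\|\le L$ for all interlacing tuples. Let $h_\infty$ be the iterated weak limit of $h$. Then
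\[
\|h_\infty\|^2\ge\lim_{\bar n}\|h(\bar n)\|^2-L^2/2 .
\]
\end{lemma}
\begin{proof}
Consider the inequality $\|h(\bar n)\|^2+\|h(\bar n')\|^2-2\langle h(\bar n),h(\bar n')\rangle\le L^2$. Take the limits in $n'_m,n_m,n'_{m-1},\dots,n'_1,n_1$, in this order. Each limit affects only one factor of the inner product, so the inner product tends to $\|h_\infty\|^2$.
\end{proof}

\begin{thm}\label{thm:branch}
There is an absolute constant $C$ with the following property. If $T$ and $T'$ are trees and $A(T)\not\subseteq A(T')$, then every map $f:S_{X_T}\to X_{T'}$ satisfies $\kappa_f(1/4)\le C\omega_f(r)$ for all $r>0$.
\end{thm}
\begin{proof}
Fix $\alpha\in A(T)\setminus A(T')$, and fix $b\in\Nat^\Nat$ with $(\alpha|n,b|n)\in T$ for all $n$. Put $\kappa=\kappa_f(1/4)$ and $L=\omega_f(r)$. We may assume that $L<\infty$. Any two points of $S_{X_T}$ lie on the unit circle of a two-dimensional subspace, and this circle has length at most $8$. Hence $f$ is bounded, say by $B$. For $N\ge0$, put
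\[
W_N=\{s\in T'\setsep\lambda(s)=\alpha|N\}.
\]
Since $\alpha\notin A(T')$, the tree $\bigcup_NW_N$ has no infinite branch.

\medskip
\noindent\emph{First step: a configuration in the sphere.}\\
Choose $k$ with $16\eps_k\le r$, and put $m=m_k$. Let $\Omega=\prod_{l\ge1}V_{\alpha|l}$, with the product of the uniform measures. For $\bar n\in[\Nat]^m$ and $v\in\Omega$, let $x(\bar n,v)$ be the $m$-flag whose first $m$ terms are the initial segments of $((\alpha,b),v)$ of lengths $n_m,n_{m-1},\dots,n_1$. Put
\[
e(\bar n,v)=\frac{e_\gamma}{\|e_\gamma\|}\in S_{X_T},\qquad\text{where }\gamma=(k,0,x(\bar n,v),[J_k]).
\]
Here $1\le\|e_\gamma\|\le5$, because $\nu(e_\gamma)^2=1+\eps_k^2$.

If two of these flags are at distance at most $1$, then $K(\gamma,\gamma')=1$. So $q(e_\gamma-e_{\gamma'})=0$ and $\|e_\gamma-e_{\gamma'}\|\le8\eps_k$. The normalized vectors are then at distance at most $16\eps_k\le r$. If two of the flags are at distance $m>2^{J_k}$, then $K(\gamma,\gamma')=0$. The normalized vectors are then at distance at least $\sqrt2/5>1/4$.

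Write $F(\bar n,v)=f(e(\bar n,v))$. The definition of $d$ now yields the following.
\begin{enumerate}[label=(\alph*)]
\item If $\bar n$ and $\bar n'$ interlace, then $\|F(\bar n,v)-F(\bar n',v)\|\le L$.
\item If $v$ and $v'$ differ only in the coordinate $N$, and $v_N,v'_N$ are adjacent, then $\|F(\bar n,v)-F(\bar n,v')\|\le L$.
\item If $1\le N\le n_1$ and $d_{\alpha|N}(v_N,v'_N)\ge m$, then $\|F(\bar n,v)-F(\bar n,v')\|\ge\kappa$.
\end{enumerate}
Indeed, in (a) and (b) the value $D=1$ works in the definition of $d$. In (c), the two flags $x,y$ satisfy $\delta(x^{1+D},y^1)\ge m>D$ for every $D<m$.

\medskip
\noindent\emph{Second step: the nodes with the correct labels are used.}\\
For a non-empty node $s\in\bigcup_NW_N$, put
\[
a_{\bar n}(s)=\big(\EE_{v\in\Omega}\|Q_sF(\bar n,v)\|^2\big)^{1/2}.
\]
The integrand depends on finitely many coordinates of $v$. Let $\alpha|N=u_{i(N)}$, and note that $i(N)\to\infty$. Suppose that $i(N)\ge k$ and $n_1\ge N$. Then at least half of the pairs of vertices of $G_{\alpha|N}$ are at distance at least $m$.

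Fix all coordinates of $v$ except $v_N$, and apply Proposition~\ref{prop:poincare} to the map $v_N\mapsto F(\bar n,v)$, using (b) and (c). Recall that $Q_s$ vanishes on $X_{T'}$ for $s\notin T'$. After averaging over the other coordinates, we get
\begin{equation}\label{eq:mass}
\kappa^2\lesssim L^2+\eps_{i(N)}B^2+\sum_{s\in W_N}a_{\bar n}(s)^2 .
\end{equation}

\medskip
\noindent\emph{Third step: these nodes do not escape.}\\
Put $a(s)=\lim_{\bar n}a_{\bar n}(s)$. Fix $N\ge1$, and consider the vectors $h(\bar n)=(a_{\bar n}(s))_{s\in W_N}$. By \eqref{eq:levels}, they form a bounded subset of $\ell_2(W_N)$. If $\bar n$ and $\bar n'$ interlace, then the triangle inequality in $L_2(\Omega;\XX)$, together with \eqref{eq:levels} and (a), gives
\[
\|h(\bar n)-h(\bar n')\|^2\le\EE_v\sum_{s\in W_N}\big\|Q_s\big(F(\bar n,v)-F(\bar n',v)\big)\big\|^2\lesssim L^2 .
\]
The iterated weak limit of $h$ is $(a(s))_{s\in W_N}$. So Lemma~\ref{lem:kalton} and \eqref{eq:mass} yield, for all large $N$,
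\begin{equation}\label{eq:tight}
\kappa^2\lesssim L^2+\eps_{i(N)}B^2+\sum_{s\in W_N}a(s)^2 .
\end{equation}

\medskip
\noindent\emph{Fourth step: conclusion.}\\
For $s\in\bigcup_lW_l$ and $N>|s|$, put
\[
\mu_N(s)=\sum_{s'\in W_N,\ s'\succeq s}a(s')^2 .
\]
Pass to the limit in finite partial sums of \eqref{eq:levels}. This shows that $\sum_{s\in W_l}a(s)^2<\infty$ for every $l\ge1$, and that $\mu_N(s)\lesssim a(s)^2$ for $s\ne\emptyset$.

Call $s$ \emph{heavy} if $\limsup_N\mu_N(s)>0$. For $N>|s|+1$, the number $\mu_N(s)$ is the sum of $\mu_N(s')$ over the immediate successors $s'\in W_{|s|+1}$ of $s$. The terms of this sum are dominated by a summable family that does not depend on $N$. By dominated convergence, every heavy node has a heavy immediate successor. Since there is no infinite branch, the root is not heavy. In other words, $\sum_{s\in W_N}a(s)^2\to0$. Letting $N\to\infty$ in \eqref{eq:tight}, we obtain $\kappa\lesssim L$.
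\end{proof}

\section{Proofs of the main theorems}\label{section:main}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The space $\XX$ is separable, and it has cotype $2$ by Lemma~\ref{lem:norm}. Given $R$, take $Z$ from Theorem~\ref{thm:LR}, and put
\[
T_\alpha=\{(u,a)\in\Tree\setsep(u,\alpha|n,a)\in Z,\text{ where }n=|u|\},\qquad X_\alpha=X_{T_\alpha}.
\]
The space $X_\alpha$ is complemented in $\XX$ by $P_{T_\alpha}$.

Fix an enumeration of $\Gamma$, and code $X_\alpha$ by listing the vectors $e_\gamma$, $\gamma\in\Gamma_{T_\alpha}$, in this order. The set $\Gamma_{T_\alpha}$ is infinite, and whether it contains a given $\gamma$ depends on finitely many coordinates of $\alpha$. So the coded norm of a fixed vector is a locally constant function of $\alpha$. This proves continuity.

Suppose that $\alpha R\beta$, with a witness $b$ as in Theorem~\ref{thm:LR}(1). By Theorem~\ref{thm:LR}(2), the map $(u,a)\mapsto(u,a+b|n)$, where $n=|u|$, sends $T_\alpha$ into $T_\beta$. It is a label-preserving order isomorphism onto a subtree. So assertion (1) follows from Proposition~\ref{prop:linear}.

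Suppose that $\alpha R\beta$ fails. By Theorem~\ref{thm:LR}(1) and the reflexivity of $R$, we have $\alpha\in A(T_\alpha)\setminus A(T_\beta)$. So Theorem~\ref{thm:branch} gives the inequality in (2). If $f$ is uniformly continuous, then letting $r\to0$ gives $\kappa_f(1/4)=0$, so $f$ is not a uniform embedding.

Finally, let $F:X_\alpha\to X_\beta$ be any map, and let $t>0$. Apply the inequality to the map $x\mapsto F(tx)$ with $r=1/t$. We get $\kappa_F(t/4)\le C\omega_F(1)$ for all $t>0$. So $F$ is not a coarse embedding.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}]
Every analytic quasi-order, or equivalence relation, is Borel reducible to one on $2^\Nat$, which we call $R$. We check that $\alpha\mapsto X_\alpha$ is a reduction of $R$ to each of the relations in question.

An isomorphic embedding $\Psi$ of Banach spaces is both a uniform and a coarse embedding. It induces the bi-Lipschitz embedding $x\mapsto\Psi x/\|\Psi x\|$ of the unit spheres, which extends radially to the unit balls. These two maps are onto if $\Psi$ is onto. So Theorem~\ref{thm:C}(1) gives one direction.

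Conversely, a uniform embedding of the space $X_\alpha$, of its ball or of its sphere into $X_\beta$ restricts to a uniform embedding of $S_{X_\alpha}$ into $X_\beta$. So Theorem~\ref{thm:C}(2) gives the other direction, also for coarse embeddings.
\end{proof}

\begin{cor}\label{cor:structure}
\begin{enumerate}
\item There are continuum many separable Banach spaces of cotype $2$ none of which embeds coarsely into another, and whose spheres are pairwise incomparable under uniform embeddings.
\item There is a separable Banach space $X$ such that the set of all $Y\in\Banach$ with $S_Y$ uniformly homeomorphic to $S_X$ is not Borel.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:C} to equality, and to an analytic equivalence relation with a non-Borel class.
\end{proof}

We refer to \cite{CDK1} for the definitions of the distances in the last corollary. The Hausdorff-Lipschitz distance is finite exactly for quasi-isometric spaces, and on Banach spaces it equals the net distance.

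\begin{cor}\label{cor:distances}
Uniform homeomorphism and coarse equivalence of separable Banach spaces are complete analytic equivalence relations. The relation $E^\rho$ is complete analytic if $\rho$ is the uniform or the net distance on Banach spaces, or the Hausdorff-Lipschitz or the Gromov-Hausdorff distance on Polish metric spaces.
\end{cor}
\begin{proof}
Except in the case of the Gromov-Hausdorff distance, each of these relations follows from isomorphism of Banach spaces, and implies uniform or coarse embeddability in both directions. So Theorem~\ref{thm:C} applies.

In the remaining case, let $M_\alpha$ be the set $X_\alpha$ with the metric $\log(1+\|x-y\|)$. An isomorphism of $X_\alpha$ onto $X_\beta$ changes this metric by a bounded amount, so it shows that $M_\alpha$ and $M_\beta$ are at finite Gromov-Hausdorff distance. Conversely, if this distance is finite, then there are maps in both directions that change the metric by a bounded amount. These maps are coarse embeddings between $X_\alpha$ and $X_\beta$.
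\end{proof}

\section{Concluding remarks and open problems}\label{section:problems}

Our spaces are not reflexive, because the vectors $e_\gamma$ with a fixed $k$ are equivalent to the unit vector basis of $\ell_1$. The method needs non-reflexivity. The spheres have to contain the interlacing graphs with short edges and with diameters bounded from below, and Kalton \cite{Kal} showed that this is impossible in a reflexive space.

\begin{question}
Does Theorem~\ref{thm:A} remain true for reflexive spaces, or for superreflexive spaces?
\end{question}

Corollary~\ref{cor:distances} concerns the relation of being at finite distance. Our argument does not determine the complexity of having uniform distance zero, which is asked about in \cite{CDK1}. That relation would require a different kind of obstruction. It refines the relation of having net distance zero, whose classes are Borel \cite{CDK1,CDK2}, whereas the obstruction in Theorem~\ref{thm:branch} is visible already on nets.

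\begin{question}
Is the relation of having uniform distance zero a complete analytic equivalence relation on $\Banach$?
\end{question}

\end{document}
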